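\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.19in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Rc{\mathrm{Rc}}
\def\SS{\mathrm{S}}
\def\tr{\mathrm{tr}}
\def\Aut{\mathrm{Aut}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\Av{\mathcal{A}}
\def\DD{\mathcal{D}}
\def\ddb{i\partial\bar\partial}

\begin{document}

\title{Compact Ancient K\"ahler--Ricci Flows Split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega(t)$ be an ancient K\"ahler--Ricci flow on a compact manifold. We prove that its universal cover is the isometric product of a flat $\CC^q$, a compact Ricci-flat manifold, and an ancient flow on a rationally connected manifold. Nothing is assumed about curvature, collapsing, or symmetry. In real dimension four, this classifies the ancient flows on all compact K\"ahler surfaces that are not rational. It also shows that a nef anticanonical bundle, which is necessary for an ancient flow to exist, is not sufficient. The proof compares the flow with its average under a torus action.
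\end{abstract}
\maketitle

\section{Introduction}

A solution of R. Hamilton's Ricci flow \cite{Ham} is \emph{ancient} if it is defined for all negative times. Such solutions arise as limits of rescalings at singularities, and shrinking and steady solitons are the self-similar ones. On a K\"ahler manifold the equation reads
\begin{equation}\label{krf}
\partial_t\omega=-\Rc(\omega),\qquad t\in(-\infty,0].
\end{equation}

In real dimension four, much is now known about K\"ahler solitons. The shrinking ones are classified; see \cite{CDS,BCCD,LW}. H. Tran \cite{Tran24} proposed to approach the general classification by detecting torus actions, and steady solitons have since been studied in \cite{Tran26,Zhang}.

Once self-similarity is dropped, there is no soliton vector field to start from. In complex dimension one, P. Daskalopoulos, R. Hamilton, and N. Sesum \cite{DHS} proved that an ancient flow on $\PP^1$ is a shrinking round sphere or a King--Rosenau solution. The classification results that we know in higher dimensions assume a curvature sign or non-collapsing; see, for example, \cite{Li24,Li26}.

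In this paper we prove a structure theorem for all compact solutions of (\ref{krf}).

\begin{theorem}\label{main}
Let $\omega(t)$ be an ancient K\"ahler--Ricci flow on a compact connected complex manifold $M$. Then the universal cover of $M$ is biholomorphic to $\CC^q\times Z\times F$ in such a way that the lifted flow is
\[\omega_{\CC^q}+\omega_Z+\omega_F(t).\]
Here $\omega_{\CC^q}$ is flat, $(Z,\omega_Z)$ is compact, simply connected, and Ricci-flat, and $\omega_F(t)$ is an ancient flow on a rationally connected projective manifold $F$. In particular, every holomorphic differential form on $M$ is parallel at all times.
\end{theorem}

Thus the classification of compact ancient flows reduces to rationally connected manifolds. For surfaces we obtain the following.

\begin{corollary}\label{surfaces}
An ancient K\"ahler--Ricci flow on a compact complex surface that is not rational is either
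\begin{itemize}
\item a static Ricci-flat metric, or
\item a quotient $(\CC\times\PP^1)/\mathbb Z^2$, where $\CC$ is flat, $\PP^1$ is a shrinking round sphere or a King--Rosenau solution, and $\mathbb Z^2$ acts by lattice translations on $\CC$ and by holomorphic isometries on $\PP^1$.
\end{itemize}
\end{corollary}

Forward in time, the existence interval of the flow is determined by cohomology \cite{TZ}. Backward in time, the cohomological condition is that $c_1(M)$ be nef. Under this condition, for every $T$ and every K\"ahler class, there is a flow on $[-T,0]$ ending in that class. Nevertheless, there may be no ancient flow at all.

\begin{corollary}\label{bundles}
Let $E$ be a holomorphic vector bundle of rank $r$ over a compact complex torus $A$. Then $\PP(E)$ carries an ancient K\"ahler--Ricci flow if and only if it is the flat bundle associated with a representation $\pi_1(A)\to \mathrm{PU}(r)$.

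In particular, if $E$ is the non-split extension of $\mathcal O$ by $\mathcal O$ over an elliptic curve, then the surface $\PP(E)$ has nef anticanonical bundle but carries no ancient K\"ahler--Ricci flow.
\end{corollary}

\begin{remark}
For static flows, Theorem \ref{main} is the Beauville--Bogomolov decomposition \cite{Bea}. For a single K\"ahler metric with $\Rc\geq0$, the corresponding isometric splitting is due to F. Campana, J.-P. Demailly, and T. Peternell \cite{CDP}. It rests on the Bochner technique and the Cheeger--Gromoll theorem \cite{CG}, both of which use the sign of the Ricci curvature.
\end{remark}

\begin{remark}
The decomposition of the underlying \emph{complex} manifold is due to J. Cao and A. H\"oring \cite{CH} in the projective case, and to S. Matsumura, J. Wang, X. Wu, and Q. Zhang \cite{MWWZ} in general. We use it as an input. What is proved here is that the \emph{metrics} split. We do not classify the flows on $F$, and we do not treat non-compact flows.
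\end{remark}

Section \ref{prelim} collects background material. The proof of Theorem \ref{main} occupies the remaining sections and goes as follows.
\begin{itemize}
\item Step 1 (Section \ref{symm}): Average the metric at a very early time $-T$ and run the flow from there. Bounds for holomorphic forms pass from the new flow to the old one, provided their potentials differ by $o(T)$ in the mean with respect to the heat kernel.
\item Step 2 (Section \ref{simply}): Average over $Z$. The difference is $O(\log T)$, and $Z$ splits off.
\item Step 3 (Section \ref{torus}): What remains is a flat bundle over a complex torus. Its monodromy may have unipotent parts and irrational rotations. We construct a compact torus action on it and estimate potentials along the orbits.
\item Step 4 (Section \ref{flat}): A Liouville-type estimate shows that invariant flows almost split. An iteration over time scales shows that the heat kernel is spread along the orbits, which supplies the hypothesis of Step 1.
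\end{itemize}

Several ingredients have precedents. Averaging the K\"ahler form and applying a Liouville theorem is used for steady solitons in \cite{Tran26}. Lemma \ref{orbit} is a qualitative relative of the large deviation estimates of J. Bourgain and M. Goldstein \cite{BG}. Lemma \ref{liouville} bounds the gradient of a solution by a function of its value, as in R. Bamler's estimate \cite{Bam}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and Convention}
Let $n=\dim_\CC M$. We write $g$ for the Hermitian form of $\omega$, and
\[\Rc=-\ddb\log\omega^n,\qquad \SS=\tr_\omega\Rc,\qquad \Delta=\tr_\omega\ddb.\]
From now on we use the backward time $\tau=-t\geq0$, so that
\[\partial_\tau\omega=\Rc,\qquad \partial_\tau\omega^n=\SS\,\omega^n.\]
The letters $C,c$ denote positive constants that are independent of all time parameters and may change from line to line.

Put $L=\partial_\tau+\Delta$, so that $Lu=0$ is the heat equation. For $\sigma\leq\tau$, let $P_{\sigma,\tau}f$ be the value at time $\sigma$ of the solution that equals $f$ at time $\tau$. This operator is positive and preserves constants, and
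\begin{equation}\label{duhamel}
P_{\sigma,\tau}u(\tau)=u(\sigma)+\int_\sigma^\tau P_{\sigma,s}(Lu)(s)\,ds.
\end{equation}

\begin{lemma}\label{bochner}
Along any compact K\"ahler--Ricci flow the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $s$ is a fixed holomorphic form or vector field, then $L|s|^2=|\nabla s|^2$. For a constant $a\geq0$, we have $L\log(a+|s|^2)\geq0$ wherever the logarithm is defined.
\item If $w$ is real and $Lw=0$ on $[0,T]$, then $L|\partial w|^2\geq0$, and $L|\partial w|\geq0$ where $\partial w\neq0$. Moreover,
\[(T-\tau)|\partial w|^2\leq\tfrac12\sup_M w(T)^2.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The Ricci terms in the Bochner formulas cancel against the time derivative of the metric. This gives $L|s|^2=|\nabla s|^2$ and $L|\partial w|^2=|\nabla\nabla w|^2+|\nabla\bar\nabla w|^2$. The inequalities for the logarithm and for $|\partial w|$ follow from Cauchy--Schwarz. For the last assertion, apply the maximum principle to $(T-\tau)|\partial w|^2+\frac12w^2$.
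\end{proof}

\subsection{Ancient K\"ahler--Ricci Flows}
Let $\omega(\tau)$, $\tau\geq0$, be an ancient flow, and fix $x_0\in M$. Define probability measures $\nu_\tau=H_\tau\,\omega(\tau)^n$ by
\[\int f\,d\nu_\tau=(P_{0,\tau}f)(x_0).\]
The heat kernel $H$ is positive and satisfies $\partial_\tau H=\Delta H-\SS H$.

\begin{lemma}\label{ancient}
The volume form $\omega(\tau)^n$ is non-decreasing in $\tau$. For $\tau\geq1$,
\[\int_M\omega(\tau)^n\leq C\tau^n,\qquad H_\tau\leq C,\qquad \int|\partial\log H|^2\,d\nu_\tau\leq\frac n\tau.\]
\end{lemma}
\begin{proof}
The maximum principle applied to $L\SS=-|\Rc|^2\leq-\SS^2/n$ on $[\tau,T]$ gives $\SS\geq-n/(T-\tau)$. Hence $\SS\geq0$. It follows that $\omega^n$ is non-decreasing and $\max H_\tau$ is non-increasing. The total volume is a polynomial in $\tau$ of degree at most $n$.

Finally, let $f=-\log H$ and $\mathcal F=\int(\SS+|\partial f|^2)\,d\nu_\tau=\int(\SS+\Delta f)\,d\nu_\tau$. Perelman's formula \cite[Section 1]{Per} gives
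\[\frac{d\mathcal F}{d\tau}=-\int\big(|\Rc+\ddb f|^2+|\nabla\nabla f|^2\big)\,d\nu_\tau\leq-\frac{\mathcal F^2}n.\]
Thus $\mathcal F\leq n/\tau$, and we use $\SS\geq0$ once more.
\end{proof}

The splitting of the flat factor will come from the next observation.

\begin{lemma}\label{parallel}
Let $\pi:M\to A=\CC^q/\Lambda$ be a holomorphic submersion onto a compact complex torus, with connected fiber $F$ over $0$. Suppose that the forms $\pi^*dz_j$ are parallel at all times. Then the flow is the quotient of a product $\omega_{\CC^q}+\omega_F(\tau)$ by $\Lambda$, acting by translations on $\CC^q$ and by holomorphic isometries on $F$.
\end{lemma}
\begin{proof}
Let $e_j$ be the lift of $\partial/\partial z_j$ orthogonal to the fibers. These fields are parallel. So they are holomorphic, they commute, and $\Rc(e_j,\cdot)=0$. By the last property, the $e_j$ and their inner products do not depend on time. Their flows identify the pull-back of $M$ to $\CC^q$ with $\CC^q\times F$, holomorphically and isometrically. Deck transformations preserve the $e_j$ and therefore have the stated form.
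\end{proof}

\subsection{Manifolds with Nef Anticanonical Bundle}
Since $[\omega(\tau)]/\tau\to2\pi c_1(M)$, a manifold with an ancient flow has nef anticanonical bundle.

\begin{theorem}[\cite{CH,MWWZ}]\label{structure}
Let $M$ be a compact K\"ahler manifold with $-K_M$ nef. There are a compact K\"ahler manifold $Y$ with $c_1(Y)=0$, a rationally connected projective manifold $F$, and a homomorphism $\rho:\pi_1(Y)\to\Aut(F)$ such that $M\cong(\widetilde Y\times F)/\pi_1(Y)$. Here $\widetilde Y$ is the universal cover and the action is diagonal.
\end{theorem}

Recall that $F$ is simply connected and has no holomorphic forms of positive degree. By \cite{Bea}, a finite \'etale cover of $Y$ is $Z\times\CC^q/\Lambda$, with $Z$ simply connected and $K_Z$ trivial. The group $\Aut^0(F)$ is linear algebraic, and it has finite index in the stabilizer of a K\"ahler class \cite{Fuj}. The monodromy preserves the restriction of a K\"ahler class of $M$. Therefore, after shrinking $\Lambda$, a finite \'etale cover of $M$ has the form
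\begin{equation}\label{cover}
Z\times M',\qquad M'=(\CC^q\times F)/\Lambda,
\end{equation}
where $\rho(\Lambda)$ lies in a connected commutative algebraic subgroup $G\subset\Aut^0(F)$.

\subsection{Plurisubharmonic Functions}
We need the following standard integrability property on real subspaces.

\begin{lemma}\label{real}
Let $h$ be plurisubharmonic on the ball of radius $4r$ about $0$ in $\CC^d$. Suppose that $h\leq\delta$ and $h(0)\geq-\delta$, with $\delta>0$. Then the mean of $e^{-ch/\delta}$ over the ball of radius $r$ in $\mathbb R^d$ is at most $C$. The constants depend only on $d$.
\end{lemma}
\begin{proof}
We may normalize so that $r=1$, $h\leq0$, and $h(0)\geq-1$. Using polar coordinates, we may assume $d=1$. By Jensen's formula, the Riesz measure $\mu$ of $h$ has bounded mass on $\{|s|\leq2\}$. The Riesz representation and Harnack's inequality give
\[h(x)\geq\int_{|s|\leq2}\log|x-s|\,d\mu(s)-C\qquad\text{for } |x|\leq1.\]
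The result follows from Jensen's inequality, because $\int_{-1}^1|x-s|^{-1/2}dx\leq C$ uniformly in $s$.
\end{proof}

\section{Symmetrization}\label{symm}

In this section, $\omega(\tau)$ is a compact ancient flow. Let $\mu_\tau$ be the geometric mean of the volume forms $\omega(\sigma)^n$ over $\sigma\in[\tau,2\tau]$. By Lemma \ref{ancient},
\begin{equation}\label{sandwich}
\omega(\tau)^n\leq\mu_\tau\leq\omega(2\tau)^n.
\end{equation}

\begin{definition}\label{defsym}
A symmetrization of the flow consists of a positive linear operator $\Av$ on $C^0(M)$ with $\Av1=1$, and continuous functions $\psi(\tau)\geq0$, with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item The function $\psi-\Av\psi$ is smooth, and $\omega+\ddb(\psi-\Av\psi)$ is K\"ahler at each time.
\item The measure $\bar\mu_\tau=e^{(\psi(\tau)-\psi(2\tau))/\tau}\mu_\tau$ satisfies $\int\Av f\,d\bar\mu_\tau=\int f\,d\bar\mu_\tau$ for all $f$.
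\item There is $C_0$ such that, for each $\eta>0$, we have $\Av\big(e^{\psi(\tau)/(\eta\tau)}\big)\leq C_0$ for all sufficiently large $\tau$.
\end{enumerate}
\end{definition}

In both of our applications, $\Av$ is the average over a family of compact submanifolds, and $\psi$ measures how far the K\"ahler potential is from its maximum on each of them. By (S3) and Jensen's inequality,
\begin{equation}\label{meanpsi}
\sup_M\Av\psi(\tau)=o(\tau).
\end{equation}

\begin{lemma}\label{crude}
For large $\tau$ and every continuous $f\geq0$,
\[\int f\,d\nu_\tau\leq C\tau^n\sup_M\big(\Av f^2\big)^{1/2}.\]
\end{lemma}
\begin{proof}
By (\ref{meanpsi}) and Jensen's inequality, $\Av e^{-\psi(\tau)/\tau}\geq\frac12$. So (S2) and (\ref{sandwich}) give
\[\int d\bar\mu_\tau\leq2\int e^{-\psi(\tau)/\tau}d\bar\mu_\tau\leq2\int d\mu_\tau\leq C\tau^n.\]
Since $H_\tau\leq C$, we also have $\nu_\tau\leq C\mu_\tau\leq Ce^{\psi(2\tau)/\tau}\bar\mu_\tau$. Thus
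\[\int f\,d\nu_\tau\leq C\int\big(\Av f^2\big)^{1/2}\big(\Av e^{2\psi(2\tau)/\tau}\big)^{1/2}d\bar\mu_\tau,\]
and (S3) concludes the proof.
\end{proof}

For large $T$, let $\omega'(\tau)$, $0\leq\tau\leq T$, be the K\"ahler--Ricci flow with
\[\omega'(T)=\omega(T)+\ddb\big(\psi(T)-\Av\psi(T)\big).\]
It exists on this whole interval by \cite{TZ}, since $[\omega'(\tau)]=[\omega(\tau)]$ is a K\"ahler class. We call it the \emph{comparison flow from time $T$}. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\omega'$ with respect to $\omega$, and set
\[\DD=\sum_j(\lambda_j-1-\log\lambda_j).\]
Each summand is non-negative. The symbols $L$, $P$, and $\nu$ continue to refer to $\omega$.

\begin{lemma}\label{compare}
Uniformly on $M$ and for $0\leq\sigma\leq T$,
\[\int_\sigma^TP_{\sigma,\tau}\DD(\tau)\,d\tau\leq P_{\sigma,T}\psi(T)+o(T).\]
\end{lemma}
\begin{proof}
Write $\omega'=\omega+\ddb D$, where
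\[\partial_\tau D=-\log\frac{\omega'^n}{\omega^n},\qquad D(T)=\psi(T)-\Av\psi(T).\]
Then $LD=\DD$. At a spatial minimum of $D$ we have $\partial_\tau D\leq0$. Hence
\[D(\sigma)\geq\min_MD(T)\geq-\sup_M\Av\psi(T).\]
Since $D(T)\leq\psi(T)$, the result follows from (\ref{duhamel}) and (\ref{meanpsi}).
\end{proof}

\begin{proposition}\label{transfer}
Let $s$ be a nowhere vanishing holomorphic form. Suppose that
\begin{enumerate}[label=(\roman*)]
\item for each $\epsilon>0$ there is $\kappa\in(0,1)$ such that, for all large $T$, the comparison flow satisfies $|s|^2_{\omega'}\leq e^\epsilon$ for $\tau\leq\kappa T$;
\item $\liminf_{T\to\infty}T^{-1}\int\psi(T)\,d\nu_T=0$.
\end{enumerate}
Then $|s|_{\omega(0)}(x_0)\leq1$.
\end{proposition}
\begin{proof}
There is $C_\epsilon$ with $\max(\log\lambda,0)\leq\epsilon+C_\epsilon(\lambda-1-\log\lambda)$ for all $\lambda>0$. Also, $|s|_\omega^2\leq|s|^2_{\omega'}\prod_j\max(\lambda_j,1)$. Thus, for $\tau\leq\kappa T$,
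\[\log|s|_\omega^2\leq(n+1)\epsilon+C_\epsilon\DD.\]
By Lemma \ref{bochner}, $\log|s|^2_{\omega(0)}(x_0)\leq\int\log|s|_\omega^2\,d\nu_\tau$. Averaging over $\tau\in[0,\kappa T]$ and using Lemma \ref{compare}, we get
\[\log|s|^2_{\omega(0)}(x_0)\leq(n+1)\epsilon+\frac{C_\epsilon}{\kappa T}\Big(\int\psi(T)\,d\nu_T+o(T)\Big).\]
Let $T\to\infty$ along a sequence given by (ii), and then let $\epsilon\to0$.
\end{proof}

\section{The Simply Connected Factor}\label{simply}

\begin{theorem}\label{Zsplit}
Let $M=Z\times M'$ be compact, with $Z$ simply connected and $K_Z$ trivial. Every ancient flow on $M$ is the product of a static Ricci-flat metric on $Z$ and an ancient flow on $M'$.
\end{theorem}
\begin{proof}
Let $p=\dim Z>0$. Since $H^1(Z,\mathbb R)=0$, we have $[\omega(0)]=[\omega_Z]+[\beta]$ for K\"ahler forms $\omega_Z$ on $Z$ and $\beta$ on $M'$. By \cite{Yau}, we may take $\omega_Z$ Ricci-flat. Choose a volume form $dV'$ on $M'$ with Ricci form $\theta$, and put $dV=\omega_Z^p\wedge dV'$. Then
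\[\omega(\tau)=\omega_Z+\beta+\tau\theta+\ddb\varphi,\qquad\partial_\tau\varphi=-\log\frac{\omega^n}{dV}.\]
Let $\Av$ be the mean over the slices $Z\times\{y\}$ with respect to $\omega_Z^p$. Let $\bar\varphi$ be the maximum of $\varphi$ over these slices, and put $\psi=\bar\varphi-\varphi$.

We check that this is a symmetrization. First, $\varphi+\psi-\Av\psi=\Av\varphi$. The corresponding form is the product of $\omega_Z$ and the mean of the K\"ahler forms $\omega|_{\{z\}\times M'}$. This gives (S1). Next,
\[\bar\mu_\tau=e^{(\bar\varphi(\tau)-\bar\varphi(2\tau))/\tau}dV,\]
which gives (S2). Finally, $\varphi$ is $\omega_Z$-plurisubharmonic on each slice. Positivity of Tian's $\alpha$-invariant \cite{Tian} gives $\Av e^{2c\psi}\leq C$ for all $\tau$, and hence (S3).

By Lemma \ref{crude}, $\int e^{c\psi(T)}d\nu_T\leq CT^n$. Therefore $\int\psi(T)\,d\nu_T\leq C\log T$. Let $\Omega$ be the pull-back of a holomorphic volume form on $Z$ of unit length for $\omega_Z$. The comparison flows are products with $\omega_Z$, so $|\Omega|_{\omega'}=1$. Proposition \ref{transfer} applies to every $x_0$ and every time translate of the flow. Thus $|\Omega|_\omega\leq1$ at all points and times.

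On a slice, $\omega(0)$ is cohomologous to $\omega_Z$, so their volume forms agree at some point. At that point $|\Omega|_\omega\geq1$. By the strong maximum principle and Lemma \ref{bochner}, $|\Omega|_\omega\equiv1$ and $\nabla\Omega=0$ at all times.

Hence the kernel $TM'$ of $\Omega$ is parallel. Its orthogonal complement is then a holomorphic subbundle, so it is the graph of a holomorphic homomorphism $TZ\to TM'$. This homomorphism vanishes, because $Z$ has no holomorphic one-forms. So the metric is a product. Its first factor has the same class and volume form as $\omega_Z$, and therefore equals $\omega_Z$.
\end{proof}

\section{The Torus Action}\label{torus}

In this section and the next, $M=(\CC^q\times F)/\Lambda$ is the manifold $M'$ of (\ref{cover}), with $q\geq1$. We write $(z,y)$ for a point of $\CC^q\times F$, and put $A=\CC^q/\Lambda$.

\subsection{The Monodromy}
We have $G=S\times U$, with $S$ an algebraic torus and $U$ unipotent. Write $\rho(\lambda)=\exp l(\lambda)$ for a real linear map $l:\CC^q\to\mathrm{Lie}(G)$. If $l_1$ is complex linear, the change of coordinates $(z,y)\mapsto(z,e^{-l_1(z)}y)$ replaces $l$ by $l-l_1$. We may therefore assume that
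\[\rho(\lambda)=k(\lambda)\,e^{\ell(\lambda)},\]
where $k(\lambda)$ lies in the maximal compact subgroup of $S$ and $\ell:\CC^q\to\mathrm{Lie}(U)$ is \emph{conjugate linear}. Let $K$ be the closure of $k(\Lambda)$, with Lie algebra $\mathfrak k$.

The commutative group $\Gamma=\CC^q\times G$ acts on $\CC^q\times F$. It contains the deck group $\Lambda=\{(\lambda,\rho(\lambda))\}$, and so it acts on $M$. Define
\[\TT=\{(b,ke^{\ell(b)}):b\in\CC^q,\ k\in K\}/\Lambda.\]
This is a compact group with Lie algebra
\[\mathfrak t=V\oplus\mathfrak k,\qquad V=\{(b,\ell(b)):b\in\CC^q\}.\]
The subgroup $\exp V$ contains $k(\Lambda)$, so it is dense in $\TT$. Hence $\TT$ is a torus, of dimension $d\geq2$. Since $\ell$ is conjugate linear,
\begin{equation}\label{modV}
(b,0)\equiv(0,-\ell(b)),\qquad i\,(b,\ell(b))\equiv(2ib,0)\pmod V.
\end{equation}
We fix Euclidean norms on all Lie algebras.

\subsection{Potentials}
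By Borel's theorem, $G$ fixes a point $y_0\in F$. It gives a section $\Sigma\cong A$ of $M\to A$. Let $\omega_A$ be the constant K\"ahler form on $A$ cohomologous to $\omega(0)|_\Sigma$, and let $\beta=\omega(0)|_{\{0\}\times F}$. Choose a volume form $dV_F$ on $F$ with Ricci form $\theta$, and put $dV=\omega_A^q\wedge dV_F$.

A \emph{cocycle} for a closed real $(1,1)$-form $\alpha$ on $F$ is a smooth function $c_h(y)$ on $G\times F$ such that
\[\mathrm{act}^*\alpha=\mathrm{pr}_F^*\alpha+\ddb c,\qquad c_{hh'}(y)=c_h(h'y)+c_{h'}(y).\]
Here $\mathrm{act}$ denotes the action map. For example, $j_h=-\log(h^*dV_F/dV_F)$ is a cocycle for $\theta$.

\begin{lemma}\label{cocycle}
The form $\beta$ has a cocycle $c$ with $c_h(y_0)=0$. For $\xi\in\mathfrak k$, $v\in\mathrm{Lie}(U)$, and $h=e^{i\xi}e^v$, we have
\[|c_h|+|j_h|\leq C\big(1+|\xi|+\log(1+|v|)\big)\quad\text{on }F.\]
\end{lemma}
\begin{proof}
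The forms that have a cocycle with this growth make up a real vector space. It contains the forms $\ddb f$, with $c_h=f\circ h-f$. It also contains the Fubini--Study form of any equivariant projective embedding, with $c_h(y)=\log(|h\hat y|^2/|\hat y|^2)$ for a vector $\hat y$ representing $y$. The classes of such embeddings span $H^{1,1}(F,\mathbb R)$, since $H^{2,0}(F)=0$. So every closed real $(1,1)$-form has a cocycle with this growth.

Two cocycles for the same form differ by a homomorphism $G\to\mathbb R$, which can be read off at $y_0$. For the cocycles just constructed, and for $j$, the value at $y_0$ is a linear combination of logarithms of moduli of algebraic characters. These are pluriharmonic, linear in $\xi$, and independent of $v$. This gives the bound for $j$ and allows the normalization of $c$.
\end{proof}

At time $\tau$, let $\gamma=(b,h)\in\Gamma$ act on functions on $\CC^q\times F$ by
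\[(\gamma\cdot u)(z,y)=u(z+b,hy)+c_h(y)+\tau j_h(y).\]
This is a group action, and $\gamma\cdot u_1-\gamma\cdot u_2=(u_1-u_2)\circ\gamma$. A \emph{potential at time $\tau$} is a smooth function $u$, fixed by $\Lambda$ under this action, such that
\[\omega_u=\omega_A+\beta+\tau\theta+\ddb u>0.\]
The difference of two potentials is a function on $M$. On $\Gamma\times(\CC^q\times F)$ we have
\begin{equation}\label{levi}
\ddb(\gamma\cdot u)=\mathrm{act}^*(\omega_u-\omega_A)-\mathrm{pr}_F^*(\beta+\tau\theta).
\end{equation}

Since $H^1(\CC^q\times F,\mathcal O)=0$, we can write $\omega(0)=\omega_A+\beta+\ddb\varphi(0)$. After subtracting a pluriharmonic function of $z$, the restriction of $\varphi(0)$ to $y=y_0$ is periodic. For $\lambda\in\Lambda$, the function $\lambda\cdot\varphi(0)-\varphi(0)$ is pluriharmonic, hence independent of $y$. It vanishes at $y_0$, so $\varphi(0)$ is a potential. Define $\varphi(\tau)$ by
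\begin{equation}\label{MA}
\partial_\tau\varphi=-\log\frac{\omega^n}{dV}.
\end{equation}
By the definition of $j$, each $\varphi(\tau)$ is a potential for $\omega(\tau)$, and $\Gamma$ maps solutions of (\ref{MA}) to solutions.

\subsection{Estimates along Orbits}
For a potential $u$, put $\bar u=\max_{\gamma\in\TT}\gamma\cdot u$. This function is continuous and fixed by $\TT$. The square root in the next lemma is what controls the unipotent part of the monodromy.

\begin{lemma}\label{lipschitz}
Let $u$ be any potential at time $\tau\geq1$. With $C$ independent of $u$,
\begin{enumerate}[label=(\roman*)]
\item $|e^{i\xi}\cdot\bar u-\bar u|\leq C\tau|\xi|$ for $\xi\in\mathfrak k$;
\item $|(b,1)\cdot\bar u-\bar u|\leq C\sqrt\tau\,|b|$ for $b\in\CC^q$;
\item $|e^{i(v+\xi)}\cdot\bar u-\bar u|\leq C\sqrt\tau\,|v|+C\tau|\xi|$ for $v\in V$ and $\xi\in\mathfrak k$.
\end{enumerate}
\end{lemma}
\begin{proof}
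Fix a point $x$. By (\ref{levi}), the function $\gamma\mapsto(\gamma\cdot\bar u)(x)$ is $\omega_A$-plurisubharmonic on $\Gamma$, and so plurisubharmonic along $G$. Below, $C'$ may depend on $u$, $\tau$, and $x$.

(i) The function $\xi\mapsto(e^{i\xi}\cdot\bar u)(x)$ is convex, by invariance under $K$. By Lemma \ref{cocycle}, it is at most $C'+C\tau|\xi|$. Hence it is $C\tau$-Lipschitz.

(ii) Let $m(b)=((b,1)\cdot\bar u)(x)$. By the first relation in (\ref{modV}), $m(b)=(e^{-\ell(b)}\cdot\bar u)(x)$. So $m$ is plurisubharmonic, and $m\leq C'+C\tau\log(1+|b|)$. The function $N(r)=\max_{|b|\leq r}m$ is convex in $\log r$. It follows that
\[N(2r)\leq N(r)+C\tau\qquad\text{for all }r>0.\]

On $V\otimes\CC$, the function $\zeta\mapsto(e^\zeta\cdot\bar u)(x)+C|\mathrm{Im}\,\zeta|^2$ is plurisubharmonic and independent of $\mathrm{Re}\,\zeta$. By the second relation in (\ref{modV}), $m+C|b|^2$ is therefore convex.

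Take $r=\sqrt\tau$, and choose $|b_1|\leq r$ with $m(b_1)=N(r)$. Convexity on the segment from $0$ to $2b_1$ gives
\[m(0)\geq2N(r)-N(2r)-Cr^2\geq N(r)-C\tau.\]
Using convexity again, for $|b|\leq r$ we obtain
\[m(b)-m(0)\leq\frac{|b|}r\big(N(r)-m(0)+Cr^2\big)\leq C\sqrt\tau\,|b|.\]
As $x$ is arbitrary, this proves (ii).

(iii) This follows from (i), (ii), and (\ref{modV}).
\end{proof}

From now on, set
\[\psi=\bar\varphi-\varphi,\qquad \Av f=\int_\TT f\circ\gamma\,d\gamma,\]
where $d\gamma$ is the Haar probability measure.

\begin{lemma}\label{orbit}
The pair $(\Av,\psi)$ is a symmetrization.
\end{lemma}
\begin{proof}
We have $\psi\circ\gamma=\bar\varphi-\gamma\cdot\varphi$ for $\gamma\in\TT$. Hence
\begin{equation}\label{average}
\varphi+\psi-\Av\psi=\int_\TT\gamma\cdot\varphi\,d\gamma,
\end{equation}
which gives (S1). By (\ref{MA}), $\bar\mu_\tau=e^{(\bar\varphi(\tau)-\bar\varphi(2\tau))/\tau}dV$. Pulling back by $\gamma=(b,h)\in\TT$ multiplies the exponential by $e^{j_h}$ and $dV$ by $e^{-j_h}$. So $\bar\mu_\tau$ is $\TT$-invariant, which gives (S2).

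To prove (S3), note that $\psi$ vanishes somewhere on every orbit. Fix a point $x$ with $\psi(x)=0$, and define
\[f(\zeta)=(e^\zeta\cdot\varphi)(x)-\bar\varphi(x)+C|\mathrm{Im}\,\zeta|^2,\qquad\zeta\in\mathfrak t\otimes\CC.\]
For a fixed large $C$, this function is plurisubharmonic by (\ref{levi}). For real $\zeta$ it equals $-\psi(e^\zeta x)$, and $f(0)=0$. If $\mathrm{Im}\,\zeta=v+\xi$, Lemma \ref{lipschitz} gives
\begin{equation}\label{upper}
f(\zeta)\leq C\sqrt\tau\,|v|+C\tau|\xi|+C|\mathrm{Im}\,\zeta|^2.
\end{equation}

Let $r\in(0,1)$. Since $\exp V$ is dense, there is $R$ such that the image of $\{v\in V:|v|\leq R\}$ is $r$-dense in $\TT$. Apply Lemma \ref{real} on $V\otimes\CC$, with radius $R+1$. By (\ref{upper}), we may take $\delta=C_R\sqrt\tau$. It follows that each ball of radius $r$ in $V$, centered at a point with $|v|\leq R$, contains a point where $f\geq-C_r\sqrt\tau$. Consequently, once $\tau$ is large in terms of $r$, every point of $\mathfrak t$ lies within $2r$ of a point $p\in\mathfrak t$ with $f(p)\geq-r\tau$.

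On the complex ball of radius $12r$ about such a point $p$, (\ref{upper}) gives $f\leq Cr\tau$. By Lemma \ref{real}, the mean of $e^{-cf/(r\tau)}$ over the real ball of radius $3r$ about $p$ is at most $C$. Here $c$ and $C$ do not depend on $r$ or $x$. So the mean over every real ball of radius $r$ is at most $3^dC$. Averaging over the centers yields
\[\Av\big(e^{c\psi/(r\tau)}\big)\leq3^dC.\]
Since $r$ is arbitrary, this is (S3).
\end{proof}

\section{Analysis of the Flat Factor}\label{flat}

We keep the notation of Section \ref{torus}. Our aim is the following result.

\begin{theorem}\label{Asplit}
Along an ancient flow on $M=(\CC^q\times F)/\Lambda$, the forms $dz_1,\dots,dz_q$ are parallel at all times.
\end{theorem}

The next two subsections verify the two hypotheses of Proposition \ref{transfer}.

\subsection{Analysis of Invariant Flows}
We start with a quantitative Liouville theorem at the critical growth rate $\sqrt\tau$.

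\begin{lemma}\label{liouville}
For $B,\epsilon>0$ there is $\kappa\in(0,\frac12)$ with the following property. Let $w$ be a real solution of the heat equation along a compact K\"ahler--Ricci flow, for $\tau\in[0,T]$. If $|w|\leq B\sqrt\tau$ for $\tau\in[\kappa T,T]$, then $|\partial w|\leq2\epsilon$ for $\tau\leq\kappa T$.
\end{lemma}
\begin{proof}
Put
\[N=\frac B{\epsilon^2},\qquad a=\frac{BN}{8\cosh(NB)},\qquad h(s)=2-\frac{\cosh(Ns)}{\cosh(NB)}.\]
Then $1\leq h\leq2$ on $[-B,B]$. Choose $\kappa$ with $\epsilon(2\kappa)^{-a}>B$. For $\tau\geq\kappa T$ and $|w|\leq B\sqrt\tau$, define
\[Q(w,\tau)=\epsilon\Big(\frac\tau{\kappa T}\Big)^ah(s),\qquad s=\frac w{\sqrt\tau}.\]
Since $Q\geq\epsilon$ and $h''<0$,
\[\frac{\tau\,(Q_\tau+Q^2Q_{ww})}{\epsilon(\tau/\kappa T)^a}\leq ah-\frac s2h'+\epsilon^2h''\leq2a-\frac{BN}2\,\frac{\cosh(Ns)}{\cosh(NB)}<0.\]

At $\tau=T/2$, Lemma \ref{bochner} gives $|\partial w|\leq B<Q$. Suppose that $|\partial w|=Q$ somewhere on $M\times[\kappa T,T/2]$, and take such a point with $\tau$ largest. There $L(|\partial w|-Q)\leq0$. On the other hand, $L|\partial w|\geq0$ and $LQ=Q_\tau+Q^2Q_{ww}<0$ at that point, a contradiction. Hence $|\partial w|\leq2\epsilon$ at $\tau=\kappa T$. The maximum principle extends this bound to smaller $\tau$.
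\end{proof}

\begin{proposition}\label{invariant}
Let $\omega'$ be the comparison flow from a large time $T$.
\begin{enumerate}[label=(\roman*)]
\item For $\zeta\in\mathfrak t$ and $\tau\leq T/2$, the induced vector field satisfies $|\zeta|^2_{\omega'}\leq CT|\zeta|^2$.
\item For each $\epsilon>0$ there is $\kappa>0$ such that, for all large $T$, we have $\omega_A\leq(1+2\epsilon)^2\omega'$ for $\tau\leq\kappa T$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\chi$ be the potential of $\omega'$ that solves (\ref{MA}) and equals (\ref{average}) at time $T$. By uniqueness it is fixed by $\TT$, so $\bar\chi=\chi$. For $\zeta\in\mathrm{Lie}(\Gamma)$, set
\[w_\zeta=\frac\partial{\partial s}\Big|_{s=0}e^{s\zeta}\cdot\chi,\qquad s\in\CC.\]
This is a complex function on $M$. Differentiating (\ref{MA}) shows that it solves the heat equation of $\omega'$. Identify $\zeta$ with the holomorphic vector field it induces. The mixed components of (\ref{levi}) give, for every $(1,0)$-vector $X$,
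\begin{equation}\label{dbar}
\bar\partial w_\zeta(\bar X)=g'(\zeta,\bar X)-g_A(\zeta,\bar X).
\end{equation}

(i) Let $\zeta\in\mathfrak t$ be a unit vector. By Lemma \ref{lipschitz}, $|w_\zeta(T)|\leq CT$. Applying Lemma \ref{bochner} to the real and imaginary parts gives $|\bar\partial w_\zeta|_{\omega'}\leq C\sqrt T$ for $\tau\leq T/2$. Taking $X=\zeta$ in (\ref{dbar}), we get $|\zeta|_{\omega'}^2\leq C+C\sqrt T\,|\zeta|_{\omega'}$, which proves (i).

(ii) Let $\zeta=(b,0)$ with $|b|_{\omega_A}=1$. By Lemma \ref{lipschitz}, $|w_\zeta|\leq C\sqrt\tau$ for $\tau\geq1$. Lemma \ref{liouville} gives $\kappa$ such that $|\bar\partial w_\zeta|_{\omega'}\leq\epsilon$ for $\tau\leq\kappa T$, provided $\kappa T\geq1$. Taking $X=\zeta$ in (\ref{dbar}) gives $|\zeta|_{\omega'}\leq1+\epsilon$. Now let $X$ be any vector projecting to $b$. Then (\ref{dbar}) gives
\[1=g_A(\zeta,\bar X)\leq\big(|\zeta|_{\omega'}+\epsilon\big)|X|_{\omega'}\leq(1+2\epsilon)|X|_{\omega'}.\qedhere\]
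\end{proof}

\subsection{Analysis of the Heat Kernel}
Lemmas \ref{crude} and \ref{orbit} only give $\int\psi(T)\,d\nu_T=o(T\log T)$. No rate is available in (S3), since $\exp V$ may fill out $\TT$ arbitrarily slowly. We remove the logarithm by an iteration. Put
\[I(T)=\int e^{4\psi(T)/T}\,d\nu_T\geq1.\]

\begin{lemma}\label{spread}
For every large $T$ there is $\sigma\in[T/8,T/4]$ such that, for all continuous $f\geq0$,
\[\int f\,d\nu_\sigma\leq C\,I(T)^{1/2}\sup_M\big(\Av f^d\big)^{1/d}.\]
\end{lemma}
\begin{proof}
Let $\zeta_1,\dots,\zeta_d$ be a basis of $\mathfrak t$, and put $E(\tau)=\sum_j\int|\zeta_j|_\omega^2\,d\nu_\tau$.

\medskip
\textbf{Claim 1:} $E(T/4)\leq CT\,I(T)$.

\textit{Proof of Claim 1:} Consider the comparison flow from time $T$. Each eigenvalue satisfies $-\log\lambda_i\leq1+\DD$, so $\omega\leq e^{1+\DD}\omega'$. By Proposition \ref{invariant}(i), the function $u=\log(1+|\zeta_j|^2_\omega/T)$ satisfies $u\leq C+\DD$ for $\tau\leq T/2$. By Lemma \ref{bochner}, $u(T/4)\leq P_{T/4,\tau}u(\tau)$. We average over $\tau\in[T/4,T/2]$ and use Lemma \ref{compare}:
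\[u(T/4)\leq C+\frac4TP_{T/4,T}\psi(T).\]
By Jensen's inequality, $e^{u(T/4)}\leq CP_{T/4,T}\,e^{4\psi(T)/T}$. Integrating against $\nu_{T/4}$ proves the claim.

\medskip
Fix a smooth $\TT$-invariant volume form $dm$ on $M$, and write $\nu_\tau=p_\tau\,dm$. In the next claim, $\zeta_j$ acts on functions as a real vector field.

\medskip
\textbf{Claim 2:} There is $\sigma\in[T/8,T/4]$ with $\sum_j\int|\zeta_jp_\sigma|\,dm\leq C\,I(T)^{1/2}$.

\textit{Proof of Claim 2:} By Lemma \ref{bochner}, $E'(\tau)=\sum_j\int|\nabla\zeta_j|^2d\nu_\tau\geq0$. By Claim 1, there is $\sigma\in[T/8,T/4]$ with $E'(\sigma)\leq CI(T)$ and $E(\sigma)\leq CT\,I(T)$. Computing the Lie derivative of $\nu_\sigma$ in two ways gives
\[(\zeta_jp_\sigma)\,dm=\big(\zeta_j\log H+\mathrm{div}_\omega\zeta_j\big)\,d\nu_\sigma.\]
By Cauchy--Schwarz and Lemma \ref{ancient},
\[\int|\zeta_jp_\sigma|\,dm\leq C\big(E(\sigma)/\sigma\big)^{1/2}+CE'(\sigma)^{1/2}\leq C\,I(T)^{1/2}.\]

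\medskip
Finally, fix $x$ and regard $p_\sigma(\gamma x)$ as a function of $\gamma\in\TT$. H\"older's inequality and the Sobolev embedding $W^{1,1}(\TT)\subset L^{d/(d-1)}(\TT)$ give
\[\Av(fp_\sigma)\leq C\big(\Av f^d\big)^{1/d}\,\Av\Big(p_\sigma+\sum_j|\zeta_jp_\sigma|\Big).\]
Integrate against the invariant form $dm$ and use Claim 2.
\end{proof}

\begin{proposition}\label{sublinear}
We have $\liminf_{T\to\infty}T^{-1}\int\psi(T)\,d\nu_T=0$.
\end{proposition}
\begin{proof}
By (S3) and Lemma \ref{crude}, $\log I(T)\leq C\log T$ for large $T$. By (S3) and Lemma \ref{spread} with $f=e^{4\psi(\sigma)/\sigma}$, for every large $T$ there is $\sigma\in[T/8,T/4]$ with
\[\log I(\sigma)\leq C+\tfrac12\log I(T).\]
Start from a large $T$ and iterate this $\lceil\log_2\log T\rceil$ times. All the times that occur are at least $T/(8\log^3T)$, so the iteration is legitimate. At the last one, $\log I\leq C$. Thus there is a sequence $T_i\to\infty$ along which $I$ is bounded.

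Let $\sigma_i\in[T_i/8,T_i/4]$ be given by Lemma \ref{spread}. For any $\eta>0$ and all large $i$, (S3) yields
\[\int e^{\psi(\sigma_i)/(d\eta\sigma_i)}\,d\nu_{\sigma_i}\leq C,\]
with $C$ independent of $\eta$. By Jensen's inequality, $\int\psi(\sigma_i)\,d\nu_{\sigma_i}\leq C\eta\sigma_i$. As $\eta$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Asplit}]
Let $\alpha$ be the pull-back of a holomorphic one-form on $A$ of unit length for $\omega_A$. Propositions \ref{invariant}(ii) and \ref{sublinear} verify the hypotheses of Proposition \ref{transfer}, for every $x_0$. Hence $|\alpha|_{\omega(0)}\leq1$ on $M$.

The class of $\omega(\tau)|_\Sigma$ is $[\omega_A]$ for every $\tau$, because $K_M|_\Sigma$ is flat. So the same argument applies to the time translates of the flow, with the same $\omega_A$. Thus $|\alpha|_\omega\leq1$ at all times. Since $\alpha$ is arbitrary, $\omega\geq\omega_A$.

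On $\Sigma$, the form $\omega-\omega_A$ is non-negative and exact, so it vanishes. Therefore $|\alpha|_\omega=1$ along $\Sigma$. By the strong maximum principle, $|\alpha|_\omega\equiv1$. Lemma \ref{bochner} then gives $\nabla\alpha=0$.
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Lift the flow to the finite cover (\ref{cover}). By Theorem \ref{Zsplit}, it is the product of a Ricci-flat metric on $Z$ and an ancient flow on $M'$. If $q\geq1$, Theorem \ref{Asplit} and Lemma \ref{parallel} split the latter on its universal cover $\CC^q\times F$.

Since $F$ has no holomorphic forms of positive degree, every holomorphic form on (\ref{cover}) is pulled back from the compact Ricci-flat manifold $Z\times A$. It is therefore parallel, by Bochner's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
If $\dim F=2$ in Theorem \ref{structure}, then $M$ is rational. If $\dim F=0$, the flow is static by Theorem \ref{main}. If $\dim F=1$, then $M$ is a $\PP^1$-bundle over an elliptic curve. By Theorem \ref{main} and Lemma \ref{parallel}, the flow is a quotient of the stated form of the product of flat $\CC$ and an ancient flow on $\PP^1$. By \cite{DHS}, the latter is a shrinking round sphere or a King--Rosenau solution.
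\end{proof}

\begin{proof}[Proof of Corollary \ref{bundles}]
If the monodromy lies in $\mathrm{PU}(r)$, the product of a flat metric and the shrinking Fubini--Study metric descends to $\PP(E)$.

Conversely, suppose that $\PP(E)$ carries an ancient flow. By Theorem \ref{main} and Lemma \ref{parallel}, it is a flat bundle whose monodromy preserves a K\"ahler metric on $\PP^{r-1}$. The monodromy then lies in a compact subgroup of $\mathrm{PGL}(r,\CC)$, and so is conjugate into $\mathrm{PU}(r)$.

For the non-split extension, $-K_{\PP(E)}=\mathcal O_{\PP(E)}(2)$ is nef \cite[Example 1.7]{DPS}. However, $E$ is not polystable, so $\PP(E)$ does not come from a representation in $\mathrm{PU}(2)$ \cite{NS}.
\end{proof}

\end{document}
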